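# Correlations Lower the Percolation Threshold of the Harmonic Crystal in Three Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider site percolation of the set $\{\phi\ge h\}$, where $\phi$ is the massless harmonic crystal (Gaussian free field) on $\mathbb Z^3$. Marinov and Lebowitz estimated its critical density $p_c$ by simulation and noted that the expected inequality $p_c<p_c^{\rm ind}$, with $p_c^{\rm ind}$ the threshold for independent sites, had no proof. We prove that $p_c<0.26<p_c^{\rm ind}$. The first bound comes from averaging the field over the boundary of a cluster with respect to harmonic measure. We show that every boundary site with too large a mean height is compensated by the configurations in which that site is occupied. The second bound comes from counting shortest paths with random tie-breaking.

## I. Introduction

When each site of $\mathbb Z^3$ is occupied independently with probability $p$, an infinite nearest neighbor cluster appears above a critical density $p_c^{\rm ind}$ [1]. Simulations give $p_c^{\rm ind}\approx0.3116$ [2].

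A basic example with long range correlations is the massless harmonic crystal, in which $x$ is occupied when the height $\phi(x)$ is at least $h$ [3]. Bricmont, Lebowitz and Maes [4] proved that its critical density satisfies $0<p_c\le\frac12$ in three dimensions. Marinov and Lebowitz [5] found $p_c=0.16\pm0.01$ numerically, and larger simulations are consistent with this value [6]. They also raised the problem of proving that $p_c<p_c^{\rm ind}$.

The rigorous theory has advanced considerably since then. The transition is nontrivial [7] and sharp [8] in every dimension $d\ge3$, and $p_c=d^{-1+o(1)}$ as $d\to\infty$ [9]. Drewitz, Prévost and Rodriguez [10] proved that $p_c<\frac12$ for all $d\ge3$. They restated the conjecture $p_c<p_c^{\rm ind}$ and noted that even the weak inequality was open. We know of no published rigorous upper bound for $d=3$ better than theirs.

Here we prove the conjecture in three dimensions.

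**Theorem.** *On $\mathbb Z^3$,*
$$p_c<0.2599\qquad\text{and}\qquad p_c^{\rm ind}>0.26 .$$

Our starting point is the idea of [4] that the heights on the boundary of a cluster determine the mean height far from it. Those heights lie strictly below $h$, a gain that has been exploited in two dimensions [11–13]. Our bounds on this gain do not suffice site by site, because a boundary site may have several high neighbors. The new step is to occupy such a site and require its exposed neighbors to be empty. These neighbors then have a low mean height and carry much more harmonic measure than the original site, and this pays for the excess.

No simulation is used. The numerical inputs are four known values of the lattice Green function and some values of the normal distribution.

Section II treats the harmonic crystal. Section III treats independent percolation and compares the thresholds. Section IV lists open problems.

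## II. The Harmonic Crystal

### A. Formulation

Let $g$ be the Green function of discrete time simple random walk on $\mathbb Z^3$. To six decimals [14],
$$g(0)=1.516386,\quad g(e_1)=0.516386,\quad g(e_1+e_2)=0.331149,\quad g(2e_1)=0.257336. \tag{1}$$
Let $\phi$ be the centered Gaussian field with covariance $g(x-y)$. Given all other heights, $\phi(x)$ is normal with variance one and mean equal to the average of its six neighbors. Other values of the coupling or temperature only rescale $\phi$ and leave $p_c$ unchanged.

Let $h_*$ be the supremum of the $h$ for which $\{\phi\ge h\}$ has an infinite cluster with positive probability. Then $p_c=\Phi(-h_*/\sqrt{g(0)})$, where $\Phi$ is the standard normal distribution function. We shall prove
$$h_*\ge h_0:=0.793 . \tag{2}$$

Fix $0<h<h_0$. Let $\Lambda=\Lambda_L=[-L,L]^3\cap\mathbb Z^3$ and $K=\mathbb Z^3\setminus\Lambda$. Let $\phi^\Lambda$ be the field with zero boundary condition on $K$, and put $\theta=\phi^\Lambda-h$. A site of $\Lambda$ is *occupied* if $\theta\ge0$ there and *empty* otherwise. Sites of $K$ count as occupied. Adjacency, paths and distances refer to the nearest neighbor graph.

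### B. Method: mean heights under sign constraints

A *system* is a pair $(N,O)$ of disjoint subsets of $\Lambda$, with $\theta$ conditioned to be negative on $N$ and nonnegative on $O$. The other sites of $\Lambda$ are *free*. We write $u(y)$ for the conditional mean of $\theta(y)$, and $m(y)$ for the average of $u$ over the neighbors of $y$.

Let $\lambda=\Phi'/\Phi$, which is decreasing and convex [15]. A normal variable with mean $m$ and variance one, conditioned to be negative, has mean
$$T_-(m)=m-\lambda(-m).$$
The function $T_-$ is negative, increasing, concave and 1-Lipschitz, with $T_-'(m)=1+\lambda(-m)T_-(m)$.

Put $\sigma=1.232$, so that $\sigma^2>g(0)$. The functions $w(t)=\sigma(t+\lambda(t))$ and $q(t)=\lambda(t)/\sigma$ are positive, $w$ is increasing and $q$ is decreasing. Define $T_+$ on $\mathbb R$ by
$$T_+\big(w(t)-q(t)\big)=w(t).$$
Then $T_+$ is positive, increasing and 1-Lipschitz, and $T_+(m)>m$. We use the following values, together with these monotonicity and Lipschitz properties, without further comment.

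| $t$ | $w-q\ge$ | $w\le$ | | $m$ | $T_-(m)\le$ |
|---|---|---|---|---|---|
| 0 | 0.3353 | 0.9830 | | −0.219 | −0.8828 |
| 0.08 | 0.4128 | 1.0197 | | −0.17 | −0.8628 |
| 0.42 | 0.7490 | 1.1965 | | −0.104 | −0.8368 |
| 0.52 | 0.8503 | 1.2554 | | −0.07 | −0.8238 |
| 0.61 | 0.9424 | 1.3113 | | 0.1 | −0.7626 |
| 0.81 | 1.1506 | 1.4455 | | 0.46 | −0.6519 |
| 0.96 | 1.3099 | 1.5556 | | 0.5 | −0.6410 |
| 1.11 | 1.4720 | 1.6739 | | 1.35 | −0.4620 |
| 1.34 | 1.7259 | 1.8710 | | 1.46 | −0.4447 |
| 1.63 | 2.0549 | 2.1455 | | 1.875 | −0.3879 |

**Lemma 1.** *In any system, $u=m$ at free sites, $u\le T_-(m)$ on $N$, and $u\le T_+(m)$ everywhere.*

*Proof.* The first two claims follow by conditioning on all other heights and, on $N$, applying Jensen's inequality. The third needs proof only for $y\in O$.

Let $f$ be the density of $\theta(y)$ on $[0,\infty)$. It is proportional to a normal density of variance at most $\sigma^2$ times the probability of the other constraints given $\theta(y)=v$. That probability is log-concave in $v$, because marginals of log-concave functions are log-concave [16]. Hence $f(v)e^{v^2/2\sigma^2}$ is log-concave.

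Given the other heights, with neighbor average $\hat m$, the variable $\theta(y)$ has mean $\hat m+\lambda(\hat m)$ and density $\lambda(\hat m)$ at zero. Therefore $u(y)=m(y)+f(0)$.

Choose $t$ with $q(t)=f(0)$. Let $f_t$ be the density of a normal variable with mean $\sigma t$ and variance $\sigma^2$, conditioned to be positive. It has mean $w(t)$, and $f_t(0)=q(t)$. Since $\log(f/f_t)$ is concave and vanishes at zero, $f-f_t$ is first nonnegative and then nonpositive. Thus $u(y)\le w(t)$. It follows that $m(y)=w(t')-q(t')$ for some $t'\le t$, and so $u(y)\le m(y)+q(t')=T_+(m(y))$. ∎

The next lemma rests on the one-dimensional case of Caffarelli's contraction principle [17], whose short proof we include.

**Lemma 2.** *Let $y$ be free in some system, and let $\Phi(t)$ be the probability that it is occupied. Then, in that system,*
$$E[\theta(y)\mid\theta(y)\ge0]\le w(t),\qquad E[\theta(y)\mid\theta(y)<0]\ge\sigma T_-(t),\qquad t\le\max\{0,\,u(y)+0.093\}.$$

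*Proof.* Let $f$ be the density of $\theta(y)$. As above, $f(v)e^{v^2/2\sigma^2}$ is log-concave. Since $f$ is a mixture of normal densities of variance one, $f(v)e^{v^2/2}$ is log-convex.

Put $G(v)=\Phi^{-1}(P(\theta(y)<v))$. Fix $v$, and let $\gamma_s$ be the normal density of variance $s^2$ having the same mass as $f$ on each side of $v$. Then $\log(f/\gamma_s)$ has a zero on each side of $v$. It is concave for $s=\sigma$ and convex for $s=1$, so $\gamma_\sigma(v)\le f(v)\le\gamma_1(v)$. This says that $1/\sigma\le G'(v)\le1$.

Consequently $\theta(y)$ has the law of $F(\xi+t)$, where $\xi$ is standard normal, $F(0)=0$ and $1\le F'\le\sigma$. This gives the first two claims. For $t\ge0$ it also gives
$$u(y)\ge t-(\sigma-1)E(\xi+t)^-\ge t-0.232/\sqrt{2\pi}>t-0.093 .\qquad∎$$

Call a system *anchored* if $N\neq\emptyset$ and every site of $O$ either is adjacent to $N$ or has two neighbors that are adjacent to $N$.

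**Lemma 3.** *In an anchored system:*

- *$u\le2.15$ everywhere;*
- *$u\le1.875$ at sites with a neighbor in $N$;*
- *$u\le1.56$ at sites with two neighbors in $N$;*
- *$u\le-0.38$ on $N$.*

*Proof.* Let $M$, $M_1$ and $M_0$ be the maxima of $u$ over $\mathbb Z^3$, over the sites adjacent to $N$, and over $N$. If $M>0$, it is attained on $O$ by the maximum principle. Lemma 1 and $T_+(m)>\max\{m,0\}$ give
$$M\le T_+\Big(\frac{2M_1+4M}6\Big),\qquad M_1\le T_+\Big(\frac{M_0+5M}6\Big),\qquad M_0\le T_-(M_1).$$
At $(M,M_1,M_0)=(2.15,\,1.875,\,-0.38)$ the right sides are at most $2.149$, $1.874$ and $-0.387$.

Suppose $\delta=\max\{M-2.15,\,M_1-1.875,\,M_0+0.38\}$ were positive. Since $T_\pm$ are increasing and 1-Lipschitz, all three differences would be smaller than $\delta$, a contradiction. Finally, a site with two neighbors in $N$ has $m\le(-0.76+8.6)/6<1.307$. ∎

### C. The boundary cluster and a local modification

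Let $C$ be the occupied cluster containing $K$. To obtain anchored systems we reveal only a thin shell of $C$.

Call two sites $*$-adjacent if they are corners of a common unit square. If $0\notin C$, let $R$ be the $*$-connected component of $0$ in $\mathbb Z^3\setminus C$. Let $\partial^-R$ be the set of sites of $R$ adjacent to its complement, and $\partial^+R$ the set of sites outside $R$ that are $*$-adjacent to $R$. Then $\partial^+R\subset C$. So $\partial^-R$ is exactly the set of sites of $R$ adjacent to $C$, and these sites are empty.

The complement of $R$ is connected, since a path starting outside $R$ cannot enter $R$ before meeting $C$. We use the following case of a theorem of Timár [18], which extends one of Kesten: *if a finite set $R\subset\mathbb Z^3$ is $*$-connected and its complement is connected, then $\partial^+R$ is connected.* Timár's hypotheses hold because unit squares generate the cycle space of $\mathbb Z^3$, their corners are pairwise $*$-adjacent, and every $*$-edge lies in one.

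Call the configuration, and the set $R$, *good* if $\operatorname{dist}(0,C)\ge3$ and $\partial^+R$ meets $K$. Both conditions depend only on $R$. A given good set $R$ occurs exactly on the event
$$E_R=\{\theta<0\text{ on }\partial^-R,\ \ \theta\ge0\text{ on }\partial^+R\cap\Lambda\}.$$
Indeed, on $E_R$ the set $\partial^+R$ is occupied, connected and meets $K$, so it lies in $C$, while $\partial^-R$ prevents $C$ from entering $R$.

Whenever $\operatorname{dist}(0,C)\ge2$, let $D$ be the component of $0$ among the sites at distance at least two from $C$. Let $S$ be the set of sites outside $D$ adjacent to $D$, and let $H(x)$ be the probability that simple random walk from $0$ first leaves $D$ at $x$. If $\operatorname{dist}(0,C)\le1$, put $H=0$.

For good $R$, the set $D$ is the component of $0$ in $R\setminus\partial^-R$, and $S\subset\partial^-R$. Thus $D$, $S$ and $H=H_R$ depend only on $R$. Define
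$$b_R(y)=E[\theta(y)\mid E_R]+h_0 .$$
This function is harmonic on $D$, so
$$b_R(0)=\sum_{x\in S}H_R(x)\,b_R(x). \tag{3}$$

We also need a geometric fact.

**(F)** *Let $x\in S$ have neighbors $z\in D$ and $y\notin D\cup S$, with $y-x\perp z-x$. Then $y+z-x\in S$.*

This holds because $y+z-x$ is adjacent to $z$, so lies in $D\cup S$, and is adjacent to $y$, so does not lie in $D$.

**The modification.** Fix a good $R$ and $x\in S$. Let $Z$ be the set of neighbors of $x$ in $D$, and $n=|Z|\in\{1,\dots,5\}$. For $y\in D\cup S$ let $a(y)$ be the probability that the walk from $y$ first visits $S$ at $x$. Let $F_{R,x}$ be the event $E_R$ with the constraint at $x$ reversed, and put
$$E_{R,x}=F_{R,x}\cap\{\theta<0\text{ on }Z\}.$$

Denote by $C'$, $R'$, $H'$ the objects belonging to a configuration in $E_{R,x}$. Since $S\setminus\{x\}$ and $Z$ are empty, $C'\cap(D\cup S)=\{x\}$. This has three consequences.

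**(P1)** $(S\setminus\{x\})\cup Z\subset\partial^-R'$ and $D\setminus Z\subset R'\setminus\partial^-R'$.

**(P2)** $H_R(x)=\sum_{z\in Z}H'(z)\,a(z)$. Indeed $0\notin Z$, the measure $H'$ is the law of the first visit to $S\cup Z$, and the walk must visit $Z$ before leaving $D$ at $x$.

**(P3)** For a fixed site $z$, the events $E_{R,x}$ with $z\in Z$ are disjoint. Indeed $x$ is the only neighbor of $z$ in $C'$, and $R$ is recovered by making $x$ empty.

We shall work in three kinds of system.

- **System I** is $(\partial^-R,\ \partial^+R\cap\Lambda)$, which is conditioning on $E_R$.
- **System II**, for $n\in\{2,3\}$, is obtained from I by moving $x$ from $N$ to $O$ and adding a proper subset $Z_0$ of $Z$ to $N$.
- **System III**, for $n\le3$, is conditioning on $E_{R'}$, where $R'$ is any good set that arises on $E_{R,x}$.

Put $Z_0=\emptyset$ in I and $Z_0=Z$ in III. In all three cases $(S\setminus\{x\})\cup Z_0\subset N$ and $D\setminus Z_0$ is free.

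All three systems are anchored. In I, a site of $\partial^+R$ that is not adjacent to $R$ is diagonally opposite a site of $R$ in a unit square. The other two corners lie outside $R$ and are adjacent to $\partial^-R$. The same argument applies to III.

In II, let $y\notin R$ be a neighbor of $x$. Since $n\ge2$, some $z\in Z$ has $z-x\perp y-x$, and (F) shows that both $y$ and $z$ are adjacent to $N$. So every site outside $R$ adjacent to $R$ is still adjacent to $N$, and the argument for I applies to $\partial^+R$. The neighbors $y$ and $z$ also verify the condition for $x$ itself.

In II let $k=|Z\setminus Z_0|$. From any starting point in $D\setminus Z_0$, the probability of leaving that set at $x$ is at most $a_k$, where
$$a_1=0.224,\qquad a_2=0.25,\qquad a_3=0.276. \tag{4}$$
To see this, note that the probability is largest at some $z\in Z\setminus Z_0$. There it equals $\frac16\sum_{z'\in Z\setminus Z_0}g_{D\setminus Z_0}(z,z')$, where $g_{D\setminus Z_0}$ is the killed Green function. Killing only at $x$ gives $g_{D\setminus Z_0}(z,z')\le g(z-z')-g(e_1)^2/g(0)$. By (1) this is at most $1.3406$ for $z'=z$ and $0.1554$ otherwise. The same computation gives $a\le0.276$ on $D$ whenever $n\le3$.

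**Lemma 4.** *In I, $u\le-0.46$ on $D\cup S$. In III, $u\le-0.46$ on $(D\cup S)\setminus\{x\}$. In II, $u\le-0.44$ on $(S\setminus\{x\})\cup Z_0$ and $u\le0.32$ on $D$.*

*Proof.* By Lemma 3 and harmonicity, $u\le\beta$ on $D$, with $\beta=-0.38$ in I and III. In II we may take $\beta=0.32$, since $0.276\cdot2.15-0.724\cdot0.38<0.32$.

Let $x'\in S\cap N$, and choose a neighbor $z\in D$ of $x'$. Consider the four neighbors $y$ of $x'$ with $y-x'\perp z-x'$. If $y\in(D\cup S)\setminus\{x\}$, then $u(y)\le\beta$. If $y\notin D\cup S$ and $y+z-x'\ne x$, then $y$ has two neighbors in $N$ by (F), so $u(y)\le1.56$.

The remaining cases require $x$ to be adjacent to $x'$ or to $z$, respectively. It cannot be adjacent to both, so at most one $y$ is exceptional. Therefore
$$m(x')\le\tfrac16(\beta+2\cdot1.875+3\cdot1.56).$$
This is below $1.35$ in I and III, and below $1.46$ in II. Sites of $Z_0$ satisfy the stronger bound $m\le(1.875+5\beta)/6$. Lemma 1 and harmonicity on $D\setminus Z_0$ finish the proof. ∎

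**Lemma 5.** *In II, $u(x)\le1.56$ for $n=2$ and $u(x)\le1.2$ for $n=3$. In III, $u(x)\le1.674,\ 1.277,\ 0.983$ for $n=1,2,3$ respectively.*

*Proof.* Let $y\notin Z$ be a neighbor of $x$. By (F), either $y\in S$, or $y$ has a distinct neighbor in $S\setminus\{x\}$ for each $z\in Z$ with $z-x\perp y-x$. There are at least $n-1$ such $z$. For $n=1$, four of the $y$ have one. For $n=2$, at least two of the $y$ have two. By Lemma 3, the sum of $u$ over the neighbors of $x$ outside $Z$ is at most
$$4\cdot1.875+2.15=9.65,\qquad 2\cdot1.56+2\cdot1.875=6.87,\qquad 3\cdot1.56=4.68$$
for $n=1,2,3$.

On $Z$ we have $u\le0.32$ in II, and $u\le T_-((1.875-5\cdot0.46)/6)<-0.82$ in III. For $n=2$ in II this gives $m(x)<1.3$. For $n=1$ and $n=2$ in III it gives $m(x)<1.472$ and $m(x)<0.8717$. Lemma 1 settles these three cases.

For $n=3$, both systems have $m(x)\le0.94$, so $u(x)\le1.312$. Each of the three neighbors outside $Z$ then satisfies
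$$u(y)\le T_+\big(\tfrac16(1.312-2\cdot0.44+3\cdot2.15)\big)\le1.446 .$$
In III this gives $m(x)\le0.313$. In II, (4) gives $u\le0.276\cdot1.312-0.724\cdot0.44<0.05$ on $Z$, so $m(x)\le0.748$. Apply Lemma 1 once more. ∎

### D. Results

We now estimate the excess at $x$, the probability of the modification, and the deficit it creates on $Z$. The constants are as follows.

| $n$ | $c_n$ | $P_n$ | $\kappa_n$ |
|---|---|---|---|
| 1 | 0.073 | 0.284 | 0.26 |
| 2 | 0.073 | 0.192 | 0.41 |
| 3 | 0.054 | 0.106 | 0.53 |

In each row,
$$c_n\le\kappa_nP_n. \tag{5}$$

**Lemma 6 (excess).** *If $n\ge4$, then $b_R(x)<0$. If $n\le3$, then $b_R(x)P(E_R)\le c_nP(F_{R,x})$.*

*Proof.* The sites of $Z$ are mutually nonadjacent. Integrate them out and condition on all heights outside $\{x\}\cup Z$. Before its sign is constrained, $\theta(x)$ is then normal with variance $s_n^2=36/(36-n)$ and mean $s_n\hat\tau$, where
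$$\hat\tau=s_n\Big(\frac16\sum_{y\sim x,\ y\notin Z}\theta(y)+\frac1{36}\sum_{z\in Z}\ \sum_{y\sim z,\ y\ne x}\theta(y)\Big).$$
Put $\tau=E[\hat\tau\mid E_R]$ and $\omega(t)=\Phi(t)/\Phi(-t)$. The function $\omega$ is convex, since $1/\Phi(-t)$ is log-convex. Jensen's inequality gives
$$b_R(x)\le h_0+s_nT_-(\tau),\qquad \frac{P(F_{R,x})}{P(E_R)}=E[\omega(\hat\tau)\mid E_R]\ge\omega(\tau). \tag{6}$$

*Case $n\le2$.* We have $T_-'(0.5)=0.2684\ldots$, $\omega(0.5)=2.241\ldots$ and $\omega'(0.5)=3.698\ldots$. Thus $c=T_-'(0.5)/\omega'(0.5)$ lies in $(0.072,0.073)$. The concave function $h_0+T_--c\,\omega$ is maximal at $0.5$, where it is at most $0.152-0.161<0$. Since $s_n\ge1$ and $T_-<0$, the claim follows.

For $n\ge3$ we first bound $\tau$ in system I. By (F), a neighbor $y\notin Z$ of $x$ either lies in $S$ or has at least $n$ neighbors in $S$, counting $x$. In the second case Lemmas 3 and 4 give $m(y)\le0.845$ for $n=3$ and $m(y)\le0.41$ for $n\ge4$. Hence $u(y)\le1.256$ and $u(y)\le1.02$ respectively. Each of the $5n$ terms in the double sum has mean at most $-0.46$.

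*Case $n\ge4$.* These bounds give $\tau<0.1$. So $b_R(x)\le0.793-1.06\cdot0.7626<0$.

*Case $n=3$.* They give $\tau<0.46$. We have $s_3=1.0444\ldots$, $T_-'(0.46)=0.275\ldots$, $\omega(0.46)=2.098\ldots$ and $\omega'(0.46)=3.445\ldots$. The concave function $h_0+s_3T_--0.054\,\omega$ has positive derivative at $0.46$, and its value there is at most $0.1122-0.1132<0$. It is therefore negative at $\tau$. ∎

**Lemma 7 (probability).** *If $n\le3$, then $P(E_{R,x})\ge P_n\,P(F_{R,x})$.*

*Proof.* For $n=2,3$, condition on $F_{R,x}$ and require the sites of $Z$ to be empty one after another. Each step takes place in a system II. Suppose $k$ sites of $Z$ are still free, and let $v$ be the bound on $u(x)$ from Lemma 5. By (4) and Lemma 4, the next site $z$ has
$$u(z)\le a_kv-0.44(1-a_k).$$
For $n=2$ this is at most $0.06$. For $n=3$ and $k=3,2,1$ it is at most $0.013$, $-0.03$ and $-0.072$. By Lemma 2, the probability that all of $Z$ is empty is at least
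$$\Phi(-0.153)^2>0.192\quad(n=2),\qquad \Phi(-0.106)\,\Phi(-0.063)\,\Phi(-0.021)>0.106\quad(n=3).$$

For $n=1$, apply Lemma 2 at $x$ in system I with the constraint at $x$ removed. Lemma 4 gives $\sigma T_-(t)\le-0.46$, whereas $\sigma T_-(2)=-0.4598\ldots$. Hence $t<2$ and
$$E[\theta(x)\mid F_{R,x}]\le w(2)<2.54 .$$
Let $Z=\{z\}$. On $F_{R,x}$, given all heights outside $D$, the height $\theta(z)$ is normal with variance at least one and mean at most $a_1\theta(x)$. So $z$ is empty with conditional probability at least $\Phi(-a_1\theta(x))$. This is convex in $\theta(x)\ge0$, so its average is at least $\Phi(-0.224\cdot2.54)>0.284$. ∎

**Lemma 8 (deficit).** *Let $n\le3$, and let $R'$ be a good set arising on $E_{R,x}$. Then $b_{R'}(z)\le-\kappa_n\,a(z)$ for every $z\in Z$.*

*Proof.* Work in system III, write $\kappa=\kappa_n$, and suppose that
$$\delta=\max_{z\in Z}\{u(z)+h_0+\kappa a(z)\}>0 .$$
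For $y\in(D\cup S)\setminus\{x\}$, let $\eta(y)$ be the probability that the walk from $y$ visits $Z$ before $S$. The function $a(y)$ is the mean of $a$ at the first visit to $S\cup Z$, so $a(y)\le0.276\,\eta(y)$. Harmonicity on $D\setminus Z$ and Lemma 4 give
$$u(y)\le-0.46\,(1-\eta(y))+(\delta-h_0)\,\eta(y)-\kappa a(y)\le-0.46+\delta-(\kappa+1.2)\,a(y),$$
where we used $(h_0-0.46)/0.276>1.2$.

Sum this over the five neighbors $y\ne x$ of a site $z\in Z$. Their values of $a$ add up to $6a(z)-1\ge0$. With Lemma 5 we obtain
$$m(z)\le\mu_n+\delta-(\kappa+1.2)\big(a(z)-\tfrac16\big),\qquad \mu_1=-0.104,\quad\mu_2=-0.17,\quad\mu_3=-0.219 .$$
On $(-\infty,0]$ we have $T_-'\ge T_-'(0)=1-2/\pi>\frac13$. Also $(\kappa+1.2)/3\ge\kappa$. Lemma 1 therefore gives
$$u(z)\le T_-(\mu_n)+\delta-\kappa\big(a(z)-\tfrac16\big).$$
The table of $T_-$ shows that $T_-(\mu_n)+\kappa_n/6<-h_0$ for $n=1,2,3$. Thus $u(z)+h_0+\kappa a(z)<\delta$ for every $z\in Z$, a contradiction. ∎

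**Proof of (2).** Let $\varepsilon_L$ be the probability that the configuration is not good. Write $b^\pm$ for the positive and negative parts of $b$. All sums over $R$ below run over good sets.

Lemmas 6 and 7, inequality (5) and (P2) give
$$\sum_RP(E_R)\sum_xH_R(x)\,b_R^+(x)\ \le\sum_{R,x:\ n\le3}\kappa_nH_R(x)P(E_{R,x})\ =\sum_{R,x:\ n\le3}\ \sum_{z\in Z}E\big[H(z)\,\kappa_na(z);\,E_{R,x}\big].$$
In the last expectation $H$ belongs to the actual configuration. If that configuration is good, with set $R'$, then $\kappa_na(z)\le b_{R'}^-(z)$ by Lemma 8. Otherwise we use $\kappa_na(z)\le1$. By (P3), no pair consisting of a configuration and a site $z$ is counted twice. Since $\sum_zH(z)\le1$, the last sum is at most
$$\sum_{R'}P(E_{R'})\sum_zH_{R'}(z)\,b_{R'}^-(z)+\varepsilon_L .$$
By (3) it follows that $\sum_RP(E_R)\,b_R(0)\le\varepsilon_L$. Applying the Cauchy–Schwarz inequality on the remaining configurations, we get
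$$h_0-h=E[\theta(0)+h_0]\le\varepsilon_L+\sqrt{(g(0)+h_0^2)\,\varepsilon_L}. \tag{7}$$

Suppose that $\{\phi\ge h\}$ almost surely has no infinite cluster. We show that $\varepsilon_L\to0$, which contradicts (7).

Fix $r\ge2$. For $r<r'<L$, the event $C\cap\Lambda_r\ne\emptyset$ requires an occupied path from $\Lambda_r$ to the boundary of $\Lambda_{r'}$. The finite-dimensional laws of $\phi^\Lambda$ converge to those of $\phi$. Letting $L\to\infty$ and then $r'\to\infty$ gives $P(C\cap\Lambda_r\ne\emptyset)\to0$.

Let $A$ be the set of sites joined to a neighbor of $K$ by a path of empty sites. If $C$ misses $\Lambda_r$ and $A$ meets it, the configuration is good. It remains to bound the probability of $B=\{A\cap\Lambda_r=\emptyset\}$, which we do by the argument of [4].

Reveal $A$ and the heights on $A$ and on the sites adjacent to $A\cup K$. The revealed sites outside $A\cup K$ have $\theta\ge0$, and they surround the unrevealed region. By the Markov property, the conditional mean of $\theta$ is nonnegative outside $A\cup K$. If $\bar\phi$ is the average of $\phi^\Lambda$ over $\Lambda_r$, it follows that $hP(B)\le E[\bar\phi;B]$. Hence
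$$P(B)\le\frac{\operatorname{Var}\bar\phi}{h^2}\le\frac1{h^2|\Lambda_r|^2}\sum_{y,y'\in\Lambda_r}g(y-y').$$
The right side does not depend on $L$ and tends to zero as $r\to\infty$. Thus $\varepsilon_L\to0$.

So there is percolation at every level $h\in(0,h_0)$, which proves (2). ∎

## III. Independent Percolation

### A. Formulation

Occupy the sites of $\mathbb Z^3$ independently with probability $p$. We refine the classical path counting bound [1]. Give the sites independent uniform labels in $[0,1]$. Call an occupied path *optimal* if it is a shortest occupied path between its endpoints and has the smallest sum of labels among such paths. If the cluster of the origin is infinite, optimal paths of every length start there.

An optimal path $\gamma=(\gamma_0,\dots,\gamma_\ell)$ is *induced*: its vertices are distinct, and only consecutive ones are adjacent. An induced path has a *turn* at $i$ if its two steps at $\gamma_i$ are perpendicular. The *corner* of that turn is the site $\gamma_{i-1}+\gamma_{i+1}-\gamma_i$, which is not on the path.

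Call a turn *fresh* if at most one earlier turn has the same corner, and *stale* otherwise. Let $J(\gamma)$ be the number of fresh turns, and put $\alpha=1-p/2$.

### B. Results

**Lemma 9.** *An induced path $\gamma$ of length $\ell$ is optimal with probability at most $p^{\ell+1}\alpha^{J(\gamma)}$.*

*Proof.* All sites of $\gamma$ must be occupied. If $c$ is the corner of exactly one turn, at $i$, then $c$ must be empty or have a larger label than $\gamma_i$. This has probability $\alpha$.

If $c$ is the corner of turns at $i<j$, then $c$ must be empty, since otherwise it gives a shortcut from $\gamma_{i-1}$ to $\gamma_{j+1}$. This has probability $1-p\le\alpha^2$, and such a corner accounts for exactly two fresh turns. The conditions for different corners involve disjoint sets of variables. ∎

**Lemma 10.** *An induced path has at most four induced one-step extensions if its last two steps form a turn, and at most three if that turn is stale.*

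*Proof.* Let the turn be at $i$, with corner $c$, and write $\gamma_{i+1}=c+e$ and $\gamma_{i-1}=c+e'$. The next step cannot be $e'$, which leads back to $\gamma_i$. It cannot be $-e$ either, since $c$ is adjacent to $\gamma_{i-1}$.

Suppose the turn is stale. Turns with the same corner have indices of equal parity, so the first one has index $j\le i-4$. The vectors $\gamma_{j-1}-c$ and $\gamma_{j+1}-c$ are distinct unit vectors, different from $e$ and $e'$. At least one of them, say $f$, is also different from $-e$. The step $f$ is then excluded too, because $\gamma_{i+1}+f$ is adjacent to the earlier vertex $c+f$. ∎

For an induced path of length $\ell\ge2$, let $v(\gamma)$ be $1.23$, $1$ or $\alpha$ according as its last two steps are parallel, form a fresh turn, or form a stale turn. Put
$$W_\ell=\sum_\gamma p^{\ell}\alpha^{J(\gamma)}v(\gamma),$$
where the sum runs over induced paths of length $\ell$ from the origin.

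A straight extension replaces the factor $v(\gamma)$ by $1.23\,p$. An extension by a turn of either kind replaces it by $p\alpha$. By Lemma 10, $W_\ell$ decays exponentially provided that
$$p(1.23+4\alpha)<1.23,\qquad p(1.23+3\alpha)<1,\qquad p(1.23+2\alpha)<\alpha .$$
At $p=0.26$ we have $\alpha=0.87$, and the left sides are $1.2246$, $0.9984$ and $0.7722$. All three inequalities hold, and they persist for slightly larger $p$. For such $p$, Lemma 9 shows that the cluster of the origin is almost surely finite. Hence
$$p_c^{\rm ind}>0.26 . \tag{8}$$

### C. Comparison of the thresholds

By (1) and (2),
$$p_c\le\Phi\big(-0.793/\sqrt{g(0)}\big)\le\Phi(-0.6439)<0.2599 .$$
Together with (8), this proves the Theorem. In particular, at density $0.26$ the harmonic crystal percolates and the independent system does not.

The upper bound on $p_c$ replaces the value $\frac12$ of [10]. The comparison does not use the simulated value of $p_c^{\rm ind}$ or the statistical confidence interval of [19]. The labels in Section III are needed: without them the same count gives only $p_c^{\rm ind}\ge\sqrt5-2\approx0.236$.

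## IV. Concluding Remarks

We have shown that the correlations of the three-dimensional harmonic crystal strictly lower the site percolation threshold, as conjectured in [5] and [10]. The bound $0.2599$ is still well above the numerical value $0.16$. Modifications that occupy several sites at once might reduce the gap.

Our estimates are specific to $\mathbb Z^3$, and we make no claim about the conjecture for $d\ge4$. They give no information on the critical exponents measured in [5] and [6].

The argument also relies on the spatial Markov property of the field, so it does not apply to the voter model, the second system studied in [5]. There Ráth and Valesin [20] proved that the transition is nontrivial for $d\ge5$, and for sufficiently spread-out interactions when $d=3,4$. To our knowledge, positivity of the threshold for the nearest neighbor voter model on $\mathbb Z^3$ remains open.
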